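\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cst}{\ifmmode\mathrm{C}^*\else$\mathrm{C}^*$\fi}
\newcommand{\Cu}{\mathrm{C}^*_u}
\newcommand{\Cr}{\mathrm{C}^*_r}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
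\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The operator approximation property for uniform Roe algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L05, Secondary 46B28, 51F30, 05C80}
\keywords{Uniform Roe algebra, operator approximation property, property A, expanders}

\begin{abstract}
We show that the operator approximation property (OAP) of a uniform Roe algebra does not imply property A, in contrast to nuclearity, exactness, local reflexivity and the strong OAP. More precisely, we construct an expander of large girth whose uniform Roe algebra has the OAP, and hence also Grothendieck's approximation property. Along the way we prove that the ghost ideal of this algebra is nuclear, using an entropy argument which compares the graphs with their random coverings. We also exhibit a sequence of finite coverings of the same graphs which is again an expander, but whose uniform Roe algebra fails the OAP.
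\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Property A, introduced by Yu \cite{Yu}, is a coarse analogue of amenability. For a metric space $X$ of bounded geometry it can be read off from the uniform Roe algebra $\Cu(X)$. Skandalis, Tu and Yu \cite{STY} proved that $X$ has property A if and only if $\Cu(X)$ is nuclear, and Sako \cite{Sako} showed that nuclearity can be replaced by exactness, or even by local reflexivity. It follows that the completely bounded approximation property and the strong operator approximation property of $\Cu(X)$ are equivalent to property A as well, because they lie between nuclearity and exactness.

One standard approximation property is missing from this list, namely the operator approximation property (OAP) of Effros and Ruan \cite{EffrosRuan}. For reduced \cst-algebras of discrete groups, Haagerup and Kraus \cite{HaagerupKraus} proved that the OAP coincides with the strong OAP, so that it implies exactness. For general \cst-algebras this fails, by work of Kirchberg \cite{Kirchberg}. To the best of our knowledge it has remained open on which side uniform Roe algebras fall, that is, whether the OAP of $\Cu(X)$ forces $X$ to have property A. The same applies to Grothendieck's approximation property, which is weaker still.

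In this paper we answer both questions in the negative. We construct an expander $X$ of large girth such that $\Cu(X)$ has the OAP (Theorem~\ref{thm:main}). This is not a general feature of expanders, or of spaces which are locally trees: there is an expander $Y$, consisting of finite coverings of the graphs in $X$, such that $\Cu(Y)$ fails the OAP (Theorem~\ref{thm:failure}).

The difficulty in proving the OAP lies with ghost operators. By a theorem of Roe and Willett \cite{RoeWillett}, non-compact ghosts exist whenever property A fails, and they cannot be approximated by truncating their matrices. The basic example is the averaging projection of an expander, which underlies the counterexamples to the coarse Baum--Connes conjecture \cite{HLS}. Willett and Yu \cite{WillettYu} raised the problem of describing the ghost ideal, see also \cite{WangZhang}, and Guo, Qian and Wang \cite{GuoQianWang} recently characterised when it is generated by the averaging projection. We show that this happens for our graphs, and deduce that the ghost ideal is nuclear. Modulo ghosts, $\Cu(X)$ is a crossed product by a free group, and we conclude by Kirchberg's observation that the OAP passes to extensions.

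Our graphs are random Schreier graphs. The strong convergence theorem of Bordenave and Collins \cite{BordenaveCollins} controls polynomials with constant coefficients on such graphs, whereas elements of $\Cu(X)$ have arbitrary bounded coefficients, which may be chosen after the graph. We get around this by applying strong convergence to random \emph{coverings} of a given graph, where the coefficients are fixed in advance. A ghost with a large eigenspace gives rise to a random labelling of very small entropy from which an eigenvector can be recovered locally. An entropy inequality then transports this labelling to a random covering with a probability that is too large to be compatible with strong convergence. The entropy functional involved is the one underlying Bowen's $f$-invariant \cite{Bowen}. Entropy inequalities were used to study eigenvectors of random regular graphs by Backhausz and Szegedy \cite{BackhauszSzegedy}, and a link between annealed entropy, temperedness and strong convergence was developed for random unitaries by Austin \cite{Austin}.

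The paper is organised as follows. Section~\ref{sec:prelim} contains background material and a localisation estimate. In Section~\ref{sec:random} we discuss random coverings, construct the graphs, and prove two entropy estimates. These are applied in Section~\ref{sec:ghosts} to determine the ghost ideal. The OAP is established in Section~\ref{sec:oap}, and Section~\ref{sec:obstruction} contains the example without the OAP.

We end with a few words on notation. The symbol $\otimes$ stands for the minimal tensor product, and $\KK=\KK(\ell^2)$ for the compact operators. For a finite set $Z$ we equip $\ell^2(Z)$ with the normalised inner product $\la\xi,\eta\ra=|Z|^{-1}\sum_z\xi(z)\overline{\eta(z)}$. Matrix entries are defined by $(T\xi)(x)=\sum_yT(x,y)\xi(y)$, so they do not depend on this normalisation, and neither do operator norms. We write $\chi_Y$ for the projection onto functions supported in $Y$, and $H$ for Shannon entropy.

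\section{Preliminaries}\label{sec:prelim}

\subsection{Approximation properties}

A \cst-algebra $B$ has the \emph{OAP} if there is a net of bounded finite rank maps $\Phi_i\colon B\to B$ which converges to the identity in the stable point-norm topology, that is,
\[
\|(\Phi_i\otimes\id)(x)-x\|\to0\qquad(x\in B\otimes\KK).
\]
The \emph{strong OAP} is obtained by replacing $\KK$ with $\mathrm{B}(\ell^2)$. Nuclear \cst-algebras have the strong OAP, the strong OAP implies exactness, and the OAP implies Grothendieck's approximation property, see \cite{EffrosRuan} and \cite[Section~12.4]{BrownOzawa}. A net which is bounded in the completely bounded norm and converges pointwise also converges in the stable point-norm topology.

For a closed subspace $E\subseteq\KK$ put
\[
F(B,E)=\{x\in B\otimes\KK\mid(\omega\otimes\id)(x)\in E\text{ for all }\omega\in B^*\}.
\]
By a theorem of Kraus \cite{Kraus}, see also \cite[Theorem~12.4.4]{BrownOzawa}, $B$ has the OAP if and only if $F(B,E)=B\otimes E$ for all such $E$.

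\subsection{Spaces of graphs}

Let $\FF$ be the free group on generators $s_1,s_2$, and let $B_r\subseteq\FF$ be the ball of radius $r$. All $\FF$-sets are right $\FF$-sets. Such a set $Z$ is a $4$-regular graph with edges $(z,zs_i)$, and it carries the unitary representation $(u_g\xi)(z)=\xi(zg)$. The \emph{girth} of $Z$ is the least length of a nontrivial element of $\FF$ which has a fixed point.

Let $(X_n)_{n\in\NN}$ be finite transitive $\FF$-sets with $|X_n|\to\infty$. The associated \emph{space of graphs} is $X=\bigsqcup_nX_n$, with a metric which restricts to the path metrics and for which the distance between distinct $X_n$ and $X_m$ tends to infinity as $n+m\to\infty$. It has \emph{large girth} if the girth of $X_n$ tends to infinity. It is an \emph{expander} if the graph Laplacians have a uniform spectral gap.

An operator $T$ on $\ell^2(X)$ has \emph{propagation} at most $r$ if $T(x,y)=0$ whenever $d(x,y)>r$. The \emph{uniform Roe algebra} $\Cu(X)$ is the norm closure of the bounded operators of finite propagation. We write $T_n=\chi_{X_n}T\chi_{X_n}$. Each $T\in\Cu(X)$ differs from its block diagonal part $\bigoplus_nT_n$ by a compact operator. Passing to the block diagonal part and taking entrywise real parts are contractive operations which do not increase propagation.

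An element $G\in\Cu(X)$ is a \emph{ghost} if its matrix entries vanish at infinity. Ghosts form a closed ideal $\II$ containing the compact operators. Approximating by operators of finite propagation, one sees that
\begin{equation}\label{eq:column}
G\in\II\quad\Longleftrightarrow\quad\sum_x|G(x,y)|^2\to0\ \text{ as }y\to\infty.
\end{equation}
Let $P_n$ be the projection onto the constant functions on $X_n$. If $X$ is an expander then $P=\bigoplus_nP_n$ is a continuous function of the Laplacian, so it is a non-compact ghost in $\Cu(X)$. In particular, expanders do not have property A, compare \cite{RoeWillett}.

\subsection{Localisation}

For an operator $T$ on a graph, set
\[
\|T\|_R=\sup\{\|T\chi_Y\|\mid\diam Y\le R\}.
\]
By \eqref{eq:column}, every ghost $G$ satisfies
\begin{equation}\label{eq:ghostlocal}
\lim_{n\to\infty}\|G_n\|_R=0\qquad(R\ge0).
\end{equation}
The following is the operator norm localisation property of trees \cite{CTWY}, with explicit constants.

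\begin{lemma}\label{lem:forest}
If $T$ is a bounded operator of propagation at most $r\ge1$ on a forest, then $\|T\|\le2\|T\|_{6r}$.
\end{lemma}

\begin{proof}
Choose a root in each component and write $|x|$ for the distance to the root. Divide the layer $\{x\mid 2rk\le|x|<2r(k+1)\}$ into pieces according to the ancestor at height $\max(2rk-r,0)$. Each piece has diameter at most $6r$, and distinct pieces for which $k$ has the same parity are more than $2r$ apart. For a fixed parity the operators $T\chi_Y$, with $Y$ a piece, therefore have orthogonal domains and orthogonal ranges. Their sum has norm at most $\|T\|_{6r}$, and $T$ is the sum of two such sums.
\end{proof}

Let $Z$ be a finite $\FF$-set of girth greater than $16r$, and let $T$ be an operator on $\ell^2(Z)$ of propagation at most $r$. Given an equivariant map $\widetilde Z\to Z$, the \emph{lift} of $T$ is
\[
(\widetilde T\xi)(y)=\sum_{g\in B_r}T(z,zg)\,\xi(yg)\qquad(y\in\widetilde Z\text{ lying over }z).
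\]
If $\FF$ acts freely on $\widetilde Z$, then $\widetilde Z$ is a forest and the map to $Z$ is isometric on sets of diameter at most $8r$. In this case Lemma~\ref{lem:forest} gives
\begin{equation}\label{eq:lift}
\|\widetilde T\|\le2\|T\|_{6r}.
\end{equation}

\section{Random coverings}\label{sec:random}

\subsection{Definitions and basic facts}

Let $Z$ be a finite $\FF$-set and $N\in\NN$. For a family $\pi=(\pi_{z,i})_{z\in Z,\,i=1,2}$ of permutations of $[N]=\{1,\dots,N\}$, let $Z^\pi$ be the set $Z\times[N]$ with the action
\[
(z,j)s_i=(zs_i,\pi_{z,i}(j)).
\]
The \emph{random covering} of degree $N$ is obtained by choosing the $\pi_{z,i}$ uniformly and independently. We write $T^\pi$ for the lift of an operator $T$ to $Z^\pi$.

We need two results on independent uniform permutations $\pi_1,\dots,\pi_d$ of $[N]$. The first is strong convergence \cite{BordenaveCollins}, see also \cite{CGTV}. Let $U_w$ be the permutation matrix corresponding to an element $w$ of the free group of rank $d$, restricted to the orthogonal complement of the constants. Then for any fixed, finitely supported family $(a_w)$ in $\mathrm{M}_k(\CC)$,
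\begin{equation}\label{eq:strong}
\Bigl\|\sum_wa_w\otimes U_w\Bigr\|\longrightarrow\Bigl\|\sum_wa_w\otimes\lambda(w)\Bigr\|\quad\text{in probability as }N\to\infty.
\end{equation}
The second is Maurey's concentration inequality \cite{Maurey}, in the form obtained from Azuma's inequality by exposing the $dN$ values one at a time. If a real function $\Lambda$ of $(\pi_1,\dots,\pi_d)$ changes by at most $\kappa$ when one permutation is composed with a transposition, then
\begin{equation}\label{eq:azuma}
\PP(\Lambda\ge\EE\Lambda+t)\le\exp\Bigl(-\frac{t^2}{2dN\kappa^2}\Bigr)\qquad(t>0).
\end{equation}

\begin{definition}
Let $A$ be a finite set. A \emph{type} over $Z$ is a family $\mu$ of probability measures $\mu_z$ on $A$ and $\mu_{z,i}$ on $A\times A$, such that $\mu_{z,i}$ has marginals $\mu_z$ and $\mu_{zs_i}$. We put
\[
f(\mu)=\frac1{|Z|}\sum_{z\in Z}\bigl(H(\mu_{z,1})+H(\mu_{z,2})-3H(\mu_z)\bigr).
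\]
A labelling $\alpha\colon Z^\pi\to A$ \emph{has type} $\mu$ if, for all $z$ and $i$, the pair $(\alpha(y),\alpha(ys_i))$ has law $\mu_{z,i}$ when $y$ is uniform in the fibre over $z$.
\end{definition}

We shall use this functional in two ways. A \emph{random} labelling $\gamma\colon Z\to A$ determines the type for which $\mu_{z,i}$ is the law of $(\gamma(z),\gamma(zs_i))$, and we write $f(\gamma)=f(\mu)$. A \emph{fixed} labelling $\alpha\colon Z\to A$ has a type over the one-point $\FF$-set, and we denote the corresponding value by $\bar f(\alpha)$. Explicitly,
\[
\bar f(\alpha)=\sum_{i=1}^2H\bigl(\alpha(z),\alpha(zs_i)\bigr)-3H\bigl(\alpha(z)\bigr),\qquad z\text{ uniform in }Z.
\]
The next lemma is the standard first moment computation, compare \cite{Bowen}.

\begin{lemma}\label{lem:count}
Let $\mu$ be a type over $Z$ with values in $\frac1N\ZZ$. The expected number of labellings of type $\mu$ of the random covering of degree $N$ is $\exp\bigl(|Z|Nf(\mu)+O(\log N)\bigr)$, where the implied constant depends only on $|Z|$ and $|A|$.
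\end{lemma}

\begin{proof}
There are $\prod_z\bigl(N!/\prod_a(N\mu_z(a))!\bigr)$ labellings with the correct distribution on each fibre. For any one of them, the permutation $\pi_{z,i}$ produces the joint law $\mu_{z,i}$ with probability
\[
\frac{\prod_a(N\mu_z(a))!\,\prod_b(N\mu_{zs_i}(b))!}{N!\,\prod_{a,b}(N\mu_{z,i}(a,b))!}
=\exp\Bigl(N\bigl(H(\mu_{z,i})-H(\mu_z)-H(\mu_{zs_i})\bigr)+O(\log N)\Bigr),
\]
by Stirling's formula. These events are independent, and the claim follows on multiplying.
\end{proof}

\subsection{The graphs}

\begin{proposition}\label{prop:graphs}
There is a space of graphs $X=\bigsqcup_nX_n$ with the following properties.
\begin{enumerate}
\item\label{it:girth} $X$ has large girth.
\item\label{it:sparse} For every $\eps>0$ there is $\delta>0$ such that, for all large $n$, every $Y\subseteq X_n$ with $|Y|\le\delta|X_n|$ spans at most $(1+\eps)|Y|$ edges.
\item\label{it:entropy} For every finite set $A$ we have $\liminf_n\min_{\alpha\colon X_n\to A}\bar f(\alpha)\ge0$.
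\item\label{it:gap} If $a,b\in\FF$ do not commute, then $\|(u_a+u_a^*+u_b+u_b^*)(1-P_n)\|\le7/2$ on $\ell^2(X_n)$ for all large $n$. For $(a,b)=(s_1,s_2)$ this holds for all $n$, so $X$ is an expander.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z_N$ be the random covering of degree $N$ of the one-point $\FF$-set. We first check that each individual requirement in (\ref{it:sparse})--(\ref{it:gap}) holds for $Z_N$ with probability tending to $1$.

Fix $\eps>0$ and choose $\delta$ with $4e\delta^\eps\le1/2$. For a set $Y$ of size $y$, any $m$ specified edges among the $2y$ edges $(z,zs_i)$ with $z\in Y$ all end in $Y$ with probability at most $(y/N)^m$. So the probability that some set of size at most $\delta N$ spans too many edges is at most
\[
\sum_{1\le y\le\delta N}\binom Ny4^y\Bigl(\frac yN\Bigr)^{(1+\eps)y}\le\sum_{1\le y\le\delta N}\bigl(4e(y/N)^\eps\bigr)^y,
\]
which tends to $0$ by dominated convergence.

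For fixed $A$ there are only polynomially many types with values in $\frac1N\ZZ$. Hence, by Lemma~\ref{lem:count}, the expected number of labellings $\alpha\colon Z_N\to A$ with $\bar f(\alpha)<-\eps$ tends to $0$.

Two non-commuting elements of $\FF$ freely generate a free subgroup. By \eqref{eq:strong} and Kesten's theorem, the norm in (\ref{it:gap}) therefore converges in probability to $2\sqrt3<7/2$.

Finally, the numbers of cycles of lengths $1,\dots,n$ in $Z_N$ converge in law to independent Poisson variables \cite{DJPP}, so the probability that $Z_N$ has girth greater than $n$ has a positive limit. Conditions (\ref{it:sparse})--(\ref{it:gap}) amount to countably many requirements. Enumerate them, starting with (\ref{it:gap}) for $(s_1,s_2)$, and let $X_n$ be a realisation of $Z_N$, for some large $N$, which has girth greater than $n$ and satisfies the first $n$ requirements. Transitivity follows from the spectral gap.
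\end{proof}

From now on $X$ denotes a fixed space of graphs as in Proposition~\ref{prop:graphs}.

\subsection{Entropy estimates}

We first show that property (\ref{it:entropy}) extends to random labellings which are sufficiently decorrelated.

\begin{lemma}\label{lem:lower}
Let $A$ be a finite set and let $\gamma_n\colon X_n\to A$ be random labellings, for $n$ in an infinite subset of $\NN$. For $m\in\NN$ let $\alpha_{n,m}\colon X_n\to A^m$ consist of $m$ independent copies of $\gamma_n$. Assume that for all $m$, $i\in\{1,2\}$ and $a,b\in A^m$, the variance of
\begin{equation}\label{eq:freq}
\frac1{|X_n|}\bigl|\{x\in X_n\mid\alpha_{n,m}(x)=a,\ \alpha_{n,m}(xs_i)=b\}\bigr|
\end{equation}
tends to $0$ as $n\to\infty$. Then $\liminf_nf(\gamma_n)\ge0$.
\end{lemma}

\begin{proof}
Let $(\nu_x)_{x\in X_n}$ be probability measures on a finite set $C$, and let $\bar\nu$ be the average of the measures $\nu_x^{\otimes m}$. We claim that
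\begin{equation}\label{eq:mixture}
0\le H(\bar\nu)-\frac m{|X_n|}\sum_xH(\nu_x)\le|C|\log(m+1).
\end{equation}
Indeed, let $x$ be uniform and let $w$ be a word with law $\nu_x^{\otimes m}$. The middle term is the mutual information of $w$ and $x$. Given the number of occurrences of each letter, $w$ is a uniformly random arrangement of these letters, independently of $x$. The letter counts take at most $(m+1)^{|C|}$ values, and \eqref{eq:mixture} follows.

Now let $\mu$ be the type of $\gamma_n$. The expectations of the frequencies \eqref{eq:freq} form the average of the measures $\mu_{x,i}^{\otimes m}$. For fixed $m$, our assumption, the uniform continuity of entropy and \eqref{eq:mixture} show that
\[
\bar f(\alpha_{n,m})\le mf(\gamma_n)+2|A|^2\log(m+1)+1
\]
with probability tending to $1$. By Proposition~\ref{prop:graphs}(\ref{it:entropy}) we obtain
\[
\liminf_nf(\gamma_n)\ge-\frac{2|A|^2\log(m+1)+1}m,
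\]
and it remains to let $m\to\infty$.
\end{proof}

The second estimate goes in the opposite direction. For a labelling $\beta$ of an $\FF$-set and $R\ge0$, write $\beta^R(z)=(\beta(zg))_{g\in B_R}$.

\begin{proposition}\label{prop:upper}
For $r\in\NN$ and $M\ge1$ there is a constant $c=c(r,M)>0$ with the following property. Let $Z$ be a finite $\FF$-set of girth greater than $16r$, and let $T$ be a real operator on $\ell^2(Z)$ of propagation at most $r$ with $\|T\|\le2$ and $\|T\|_{6r}\le1/50$. Let $\beta\colon Z\to\{-1,0,1\}$ be a random labelling with the same law as $-\beta$. Suppose that, for some $\rho\ge0$ and odd functions $\phi_z\colon\{-1,0,1\}^{B_\rho}\to[-M,M]$, the random vector $\zeta(z)=\phi_z(\beta^\rho(z))$ satisfies
\begin{equation}\label{eq:test}
\EE\|\zeta\|^2<4,\qquad\EE\la T\zeta,\zeta\ra>1/2.
\end{equation}
Then
\[
f(\beta^{r+\rho})\le\frac1{|Z|}\sum_{z\in Z}H(\beta(z))-c.
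\]
\end{proposition}

It will be crucial that $c$ does not depend on $\rho$.

\begin{proof}
The conditions \eqref{eq:test} are open, and both sides of the conclusion depend continuously on the law of $\beta$. We may therefore assume that this law is rational. Let $N$ run through the multiples of a common denominator and consider the random covering $Z^\pi$ of degree $N$. Let $\mathcal V$ be the set of functions $\eta\colon Z\times[N]\to[-M,M]$ with $\|\eta\|\le2$ which have mean zero on every fibre, and put
\[
\Lambda(\pi)=\max_{\eta\in\mathcal V}\la T^\pi\eta,\eta\ra.
\]
We shall estimate $\PP(\Lambda\ge1/2)$ from above and from below.

For the upper bound, note that $T^\pi$ is a polynomial in the permutation matrices of the $\pi_{z,i}$ and their adjoints, with fixed coefficients in $\mathrm{B}(\ell^2(Z))$. Substituting free generators in their regular representation gives the lift of $T$ to a covering of $Z$ on which $\FF$ acts freely. By \eqref{eq:lift} this lift has norm at most $1/25$. So \eqref{eq:strong} shows that $\Lambda\le1/5$ with probability tending to $1$. Since $|\Lambda|\le2|B_r|M^2$, we get $\EE\Lambda\le1/4$ for large $N$.

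Composing one $\pi_{z,i}$ with a transposition alters two edges. For each $g\in B_r$ this changes $yg$ for at most $2r$ points $y\in Z\times[N]$. As the entries of $T$ are bounded by $2$, the value of $\Lambda$ changes by at most $C/(|Z|N)$, where $C=8r|B_r|M^2$. Applying \eqref{eq:azuma} with $d=2|Z|$ and $t=1/4$ yields, for large $N$,
\begin{equation}\label{eq:rare}
\PP(\Lambda\ge1/2)\le e^{-c|Z|N},\qquad c=\frac1{64C^2}.
\end{equation}

For the lower bound, put $R=r+\rho$ and let $\mu$ be the type of $\beta^R$. Suppose that $\alpha\colon Z^\pi\to\{-1,0,1\}^{B_R}$ is a labelling of type $\mu$, and let $b(y)=\alpha(y)(e)$. Every pair $(a,a')$ in the support of $\mu_{z,i}$ satisfies $a'(g)=a(s_ig)$ whenever $g,s_ig\in B_R$. By induction on word length it follows that $\alpha=b^R$. This has two consequences.

Firstly, for given $\pi$ the labelling $\alpha$ is determined by $b$, whose distribution on the fibre over $z$ is the law of $\beta(z)$. So $Z^\pi$ has at most $\exp\bigl(N\sum_zH(\beta(z))\bigr)$ labellings of type $\mu$.

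Secondly, define $\eta(y)=\phi_z(b^\rho(y))$ for $y$ lying over $z$. Then $\eta(y)$ and $(T^\pi\eta)(y)$ are obtained from $\alpha(y)$ by the same formulas which give $\zeta(z)$ and $(T\zeta)(z)$ in terms of $\beta^R(z)$. Hence the mean of $\eta$ on the fibre over $z$ is $\EE\zeta(z)$, which is zero by symmetry, and
\[
\|\eta\|^2=\EE\|\zeta\|^2,\qquad\la T^\pi\eta,\eta\ra=\EE\la T\zeta,\zeta\ra.
\]
Thus $\eta\in\mathcal V$ and $\Lambda(\pi)>1/2$.

Combining these two observations with Lemma~\ref{lem:count}, we arrive at
\[
\exp\bigl(|Z|Nf(\mu)+O(\log N)\bigr)\le\exp\Bigl(N\sum_zH(\beta(z))\Bigr)\,\PP(\Lambda\ge1/2).
\]
Now insert \eqref{eq:rare} and let $N\to\infty$.
\end{proof}

\section{Ghost operators}\label{sec:ghosts}

The aim of this section is the following description of the ghost ideal of $\Cu(X)$.

\begin{theorem}\label{thm:ghost}
The ghost ideal $\II$ is generated by $P$, and it is nuclear.
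\end{theorem}

For the proof we show that ghosts cannot concentrate on small sets, and that they have boundedly many large singular values in each block.

\subsection{Small sets}

We start with a graph theoretic lemma. Decompositions of locally sparse graphs into long paths of this kind go back to \cite{ABLT}.

\begin{lemma}\label{lem:paths}
Let $m\in\NN$ and $\ell=2m+2$. Let $W$ be a finite graph of girth greater than $\ell$ in which every set $Y$ of vertices spans at most $(1+\frac1{6\ell})|Y|$ edges. Then there is a set $E$ of edges, any two of which are at distance greater than $m$, such that deleting $E$ leaves a forest.
\end{lemma}

\begin{proof}
We use induction on the number $v$ of vertices. A vertex of degree at most one can be removed without affecting cycles or distances, so assume that all degrees are at least two.

We claim that $W$ contains a path of $\ell$ vertices of degree two. This is clear if some component is a cycle. Otherwise, note that $\sum_x(\deg x-2)\le v/(3\ell)$. So there are at most $v/(3\ell)$ vertices of degree at least three, and their degrees sum to at most $v/\ell$. The remaining vertices form at most $v/(2\ell)$ maximal paths. If all of these had fewer than $\ell$ vertices we would get $v\le v/(3\ell)+v/2$, which is absurd.

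Remove such a path, apply the induction hypothesis, and add the middle edge of the path to the resulting set of edges. Deleting the enlarged set leaves a forest. The middle edge has distance at least $m+1$ from every vertex outside the path. Traversing the path takes $\ell+1$ steps, so it creates no new connections of length at most $m$.
\end{proof}

\begin{proposition}\label{prop:small}
Let $G$ be a block diagonal ghost and $\eps>0$. There is $\delta>0$ such that, for all large $n$, we have $\|G_n\chi_Y\|\le\eps$ for every $Y\subseteq X_n$ with $|Y|\le\delta|X_n|$.
\end{proposition}

\begin{proof}
Choose a block diagonal $T$ of propagation at most $r\ge1$ with $\|G-T\|\le\eps/5$. Let $W$ be the subgraph induced on the $r$-neighbourhood of $Y$, which has at most $|B_r||Y|$ vertices. Then $T\chi_Y$ is an operator on $\ell^2(W)$ of propagation at most $r$ for the path metric of $W$. If $\delta$ is small and $n$ is large, then by Proposition~\ref{prop:graphs}(\ref{it:girth}),(\ref{it:sparse}) we may apply Lemma~\ref{lem:paths} to $W$ with $m=4r$. Let $E$ be the resulting set of edges.

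Let $Y_1$ consist of the points of $Y$ within distance $r$ of $E$ in $W$, and put $Y_2=Y\setminus Y_1$. The set $Y_1$ is a union of sets of diameter at most $2r+1$ which are more than $2r$ apart in $W$. Hence $\|T\chi_{Y_1}\|\le\|T_n\|_{6r}$. Paths of length at most $r$ starting in $Y_2$ avoid $E$, so $T\chi_{Y_2}$ has propagation at most $r$ on the forest obtained by deleting $E$. Lemma~\ref{lem:forest} gives $\|T\chi_{Y_2}\|\le2\|T_n\|_{6r}$. Altogether,
\[
\|G_n\chi_Y\|\le\|G-T\|+3\|T_n\|_{6r}\le\tfrac45\eps+3\|G_n\|_{6r},
\]
and we conclude using \eqref{eq:ghostlocal}.
\end{proof}

\subsection{Singular values}

\begin{proposition}\label{prop:rank}
Let $G$ be a block diagonal ghost and $\eps>0$. The number of singular values of $G_n$ exceeding $\eps$ is bounded independently of $n$.
\end{proposition}

\begin{proof}
Suppose not. The operator $G^*G+\overline{G^*G}$, where the bar denotes entrywise conjugation, is a real ghost dominating $G^*G$. Apply to it a continuous function $[0,\infty)\to[0,1]$ which vanishes at $0$ and equals $1$ on $[\eps^2,\infty)$. We obtain a real block diagonal ghost, again denoted $G$, such that $0\le G\le1$ and the dimensions $k_n$ of the spaces $V_n=\ker(1-G_n)$ are unbounded. In the rest of the proof, $n$ is large and belongs to an infinite set along which $k_n\to\infty$.

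Let $e_1,\dots,e_{k_n}$ be a real orthonormal basis of $V_n$, and consider the random vector
\[
\xi=k_n^{-1/2}\sum_j\omega_je_j,
\]
where the $\omega_j$ are independent standard Gaussians. For random vectors we write $\|\cdot\|_\EE=(\EE\|\cdot\|^2)^{1/2}$. Then $G\xi=\xi$, $\|\xi\|_\EE=1$ and $\EE\|\xi\|^4\le3$.

\emph{Step 1: choice of constants.} All choices in this step are independent of $n$. Pick a real block diagonal operator $T$ of propagation at most $r\ge1$ with $\|G-T\|\le1/100$. By \eqref{eq:ghostlocal} we have $\|T_n\|_{6r}\le1/50$ for large $n$.

For $M\ge1$ let $\theta(t)=\max(-M,\min(t,M))$. Let $\delta$ be given by Proposition~\ref{prop:small} for $G$ and the tolerance $1/200$. If $\|\xi\|^2\le\delta M^2$, then $Y=\{x\mid|\xi(x)|>M\}$ has at most $\delta|X_n|$ elements, so that
\[
\|\xi-\theta(\xi)\|\le\|\chi_YG_n\xi\|\le\|\xi\|/200.
\]
As $\|\xi-\theta(\xi)\|\le\|\xi\|$ in any case, we get $\|\xi-\theta(\xi)\|_\EE^2\le200^{-2}+3/(\delta M^2)$. We can thus fix $M$ such that
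\begin{equation}\label{eq:trunc}
\|\xi-\theta(\xi)\|_\EE\le1/100.
\end{equation}
Let $c=c(r,M)$ be the constant from Proposition~\ref{prop:upper}. Choose $p\in(0,1)$ so small that every $\{-1,0,1\}$-valued random variable which is nonzero with probability at most $p$ has entropy at most $c/2$. Finally, choose a real block diagonal operator $S$ of finite propagation $\rho$ with
\[
\|G-S\|\le\frac{\sqrt p}{100M}.
\]
By \eqref{eq:column}, for large $n$ we have
\begin{equation}\label{eq:Scol}
\sum_x|S(x,y)|^2\le\frac p{(50M)^2}\qquad(y\in X_n).
\end{equation}

\emph{Step 2: a sparse labelling.} Conditionally on $\xi$, define $\beta\colon X_n\to\{-1,0,1\}$ independently at each point, by letting $\beta(x)$ be the sign of $\xi(x)$ with probability $p|\theta(\xi(x))|/M$, and $0$ otherwise. Then $\beta$ has the same law as $-\beta$, and $H(\beta(x))\le c/2$ for all $x$. Put
\[
v=\frac Mp\,\beta,\qquad\zeta=\theta(Sv).
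\]
Thus $\zeta(x)$ is an odd function of $\beta^\rho(x)$ with values in $[-M,M]$.

Given $\xi$, the variables $v(y)-\theta(\xi(y))$ are independent, with mean zero and variance at most $M^2/p$. So \eqref{eq:Scol} implies $\|S(v-\theta(\xi))\|_\EE\le1/50$. Since $\theta$ is $1$-Lipschitz and $\|S\|\le2$, we obtain from \eqref{eq:trunc} that
\begin{align*}
\|\zeta-\xi\|_\EE&\le\|Sv-\xi\|_\EE+\|\theta(\xi)-\xi\|_\EE\\
&\le\|S(v-\theta(\xi))\|_\EE+3\|\theta(\xi)-\xi\|_\EE+\|S-G\|\le1/10.
\end{align*}
In particular $\EE\|\zeta\|^2\le1.21$. As $G_n$ dominates the projection onto $V_n$, we also have $\EE\la G\zeta,\zeta\ra\ge0.81$, and hence $\EE\la T\zeta,\zeta\ra>1/2$. With $R=r+\rho$, Proposition~\ref{prop:upper} now gives
\begin{equation}\label{eq:negative}
f(\beta^R)\le-c/2
\end{equation}
for all large $n$.

\emph{Step 3: decorrelation.} We verify the hypothesis of Lemma~\ref{lem:lower} for $\gamma_n=\beta^R$. Fix $m$, and take $m$ independent copies $(\xi_l,\beta_l)$ of $(\xi,\beta)$. The frequency \eqref{eq:freq} is the average over $x\in X_n$ of the indicator of an event which either is empty or prescribes some of the values $\beta_l(xg)$, for $1\le l\le m$ and $g\in B_{R+1}$. The constants implied below may depend on $m$, $R$ and $M$, but not on $n$.

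Given $\xi_1,\dots,\xi_m$, the events belonging to points at distance greater than $2R+2$ are independent. So the conditional variance of the frequency is $O(1/|X_n|)$. Moreover, the conditional probability of the event at $x$ is zero, or a product of at most $m|B_{R+1}|$ factors in $[0,1]$, each of which is a $1$-Lipschitz function of a single value $\xi_l(xg)$. Averaging over $x$ and using the Cauchy--Schwarz inequality, we see that the conditional expectation of the frequency is an $O(1)$-Lipschitz function of $(\xi_1,\dots,\xi_m)$ for the normalised $\ell^2$-norm. It is therefore an $O(k_n^{-1/2})$-Lipschitz function of the underlying standard Gaussians, and by the Gaussian Poincar\'e inequality its variance is $O(1/k_n)$.

Thus the variance of \eqref{eq:freq} tends to $0$. Lemma~\ref{lem:lower} yields $\liminf_nf(\beta^R)\ge0$, contradicting \eqref{eq:negative}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ghost}]
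Let $J\subseteq\II$ be the closed ideal of $\Cu(X)$ generated by $P$. It contains the rank one operator $P_1$, and hence all compact operators. So it suffices to show that every block diagonal ghost $G$ with $\|G\|\le1$ belongs to $J$.

Let $\eps>0$. By Proposition~\ref{prop:rank} there is $K\in\NN$ such that each $G_n$ is within $\eps$ of a sum of at most $K$ operators $t\la\,\cdot\,,\xi\ra\eta$, where $\eps<t\le1$ and $\xi,\eta$ are unit vectors with $G_n\xi=t\eta$ and $G_n^*\eta=t\xi$. For $Y\subseteq X_n$ we have
\[
\|\chi_Y\xi\|\le\eps^{-1}\|G_n\chi_Y\|,\qquad\|\chi_Y\eta\|\le\eps^{-1}\|G_n^*\chi_Y\|.
\]
A unit vector exceeds $M$ in modulus at no more than $|X_n|/M^2$ points. Applying Proposition~\ref{prop:small} to $G$ and $G^*$, we find $M$ such that, for large $n$, setting the values of modulus greater than $M$ to zero changes each $\xi$ and $\eta$ by at most $\eps/K$ in norm. After increasing $M$ this holds for all $n$.

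The operator $\la\,\cdot\,,\xi\ra\eta$ equals $\eta P_n\bar\xi$, where functions act by multiplication. Consequently $G$ is within $3\eps$ of an operator $\sum_{j=1}^Kh_jPh'_j$ with $h_j,h_j'\in\ell^\infty(X)$. This proves $J=\II$.

We conclude that $\II$ is Morita equivalent to its corner $P\,\Cu(X)P$. Identifying the range of $P$ with $\ell^2(\NN)$, this corner is $\ell^\infty(\NN)+\KK(\ell^2(\NN))$, which is nuclear. Since nuclearity is invariant under Morita equivalence \cite{Beer}, the ideal $\II$ is nuclear.
\end{proof}

\section{The operator approximation property}\label{sec:oap}

We can now state our main result.

\begin{theorem}\label{thm:main}
Let $X$ be the expander of large girth from Proposition~\ref{prop:graphs}. Then $\Cu(X)$ has the OAP, although $X$ does not have property A.
\end{theorem}

Two further ingredients are needed. The first is the well-known description of the quotient by the ghost ideal for graphs of large girth, compare \cite{WillettYu,FinnSellWright}. We include the argument.

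\begin{lemma}\label{lem:quotient}
Let $D=\ell^\infty(X)/c_0(X)$. Then $\Cu(X)/\II\cong D\rtimes_r\FF$, and this algebra has the OAP.
\end{lemma}

\begin{proof}
The operators $T=\sum_{g\in B_r}t_gu_g+C$, with $r\ge1$, $t_g\in\ell^\infty(X)$ and $C$ compact, form a dense $*$-subalgebra of $\Cu(X)$. Since $X$ has large girth, the class $\dot t_g\in D$ is represented by the function $x\mapsto T(x,xg)$. So $\Psi(T)=\sum_g\dot t_g\lambda_g$ is a well-defined $*$-homomorphism into $D\rtimes_r\FF$ with dense range.

For each $m$, the algebra $D\rtimes_r\FF$ is a quotient of $\ell^\infty(\bigsqcup_{n\ge m}X_n)\rtimes_r\FF$. For large $m$, the norm of $\sum_gt_g\lambda_g$ in the latter algebra is the supremum of the norms of the lifts of $\sum_gt_gu_g$ along the orbit maps $\FF\to X_n$, $n\ge m$. Letting $m\to\infty$ and using \eqref{eq:lift}, we get $\|\Psi(T)\|\le2\|T\|$. Hence $\Psi$ extends to a surjective $*$-homomorphism on $\Cu(X)$.

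Let $\mathcal E\colon D\rtimes_r\FF\to D$ be the canonical faithful conditional expectation. Then $\mathcal E(\Psi(T^*T))$ is the class of the function $y\mapsto\sum_x|T(x,y)|^2$, so $\ker\Psi=\II$ by \eqref{eq:column}.

It remains to verify the OAP. Since $\FF$ is weakly amenable \cite{DeCanniereHaagerup}, there are finitely supported functions $\varphi_i$ on $\FF$, converging pointwise to $1$, whose Herz--Schur norms are bounded. The associated multipliers $m_i$ on $D\rtimes_r\FF$ are uniformly completely bounded, see \cite[Section~12.3]{BrownOzawa}, so they converge to the identity in the stable point-norm topology. Let $(\vartheta_j)$ be finite rank completely positive contractions on the commutative algebra $D$ converging pointwise to the identity. For fixed $i$, the finite rank maps
\[
x\longmapsto\sum_g\varphi_i(g)\,\vartheta_j\bigl(\mathcal E(x\lambda_g^*)\bigr)\lambda_g
\]
have completely bounded norm at most $\sum_g|\varphi_i(g)|$ and converge pointwise to $m_i$. So each $m_i$, and therefore the identity, lies in the stable point-norm closure of the finite rank maps.
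\end{proof}

The second ingredient is due to Kirchberg \cite{Kirchberg}, who used it to obtain non-exact \cst-algebras with the OAP. Again we give the short proof.

\begin{lemma}\label{lem:extension}
Let $I$ be a closed ideal in a unital \cst-algebra $B$. If $I$ and $B/I$ have the OAP, then so does $B$.
\end{lemma}

\begin{proof}
Let $E\subseteq\KK$ be a closed subspace, $x\in F(B,E)$ and $\eps>0$. The image of $x$ in $(B/I)\otimes\KK$ lies in $F(B/I,E)=(B/I)\otimes E$, so it is at distance less than $\eps$ from the image of some $y\in B\otimes E$. As $(B/I)\otimes\KK=(B\otimes\KK)/(I\otimes\KK)$, there is an element $e$ of an approximate unit of $I$ with $\|((1-e)\otimes1)(x-y)\|<\eps$. Then $x$ is within $\eps$ of
\[
(e\otimes1)x+((1-e)\otimes1)y.
\]
The first summand lies in $F(I,E)=I\otimes E$ and the second in $B\otimes E$. Hence $F(B,E)=B\otimes E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
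The ideal $\II$ is nuclear by Theorem~\ref{thm:ghost}, so it has the OAP. The quotient $\Cu(X)/\II$ has the OAP by Lemma~\ref{lem:quotient}, and Lemma~\ref{lem:extension} applies. Being an expander, $X$ does not have property A.
\end{proof}

Together with Sako's theorem \cite{Sako} we obtain the following.

\begin{corollary}
There is a uniform Roe algebra which has the OAP and Grothendieck's approximation property, but which is neither exact nor locally reflexive. In particular, the OAP and the strong OAP are not equivalent for uniform Roe algebras.
\end{corollary}

\section{An obstruction}\label{sec:obstruction}

In this final section we show that the conclusion of Theorem~\ref{thm:main} can be destroyed by passing to finite coverings.

\begin{theorem}\label{thm:failure}
There is an expander $Y=\bigsqcup_nY_n$ of large girth, with $Y_n$ a covering of $X_n$, such that $\Cu(Y)$ does not have the OAP.
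\end{theorem}

Recall from \cite{HaagerupKraus} that a countable group $\Gamma$ has the \emph{approximation property} (AP) if there is a net in the Fourier algebra $\mathrm{A}(\Gamma)$ which converges weak$^*$ to $1$ in the space of Herz--Schur multipliers. By \cite[Proposition~1.5]{HaagerupKraus}, the weak$^*$-continuous functionals on this space are of the form
\begin{equation}\label{eq:functional}
\varphi\longmapsto\omega\bigl((m_\varphi\otimes\id)(y)\bigr),
\end{equation}
where $m_\varphi(\lambda_g)=\varphi(g)\lambda_g$, $y\in\Cr(\Gamma)\otimes\KK$, and $\omega$ is a normal functional on $\mathrm{B}(\ell^2(\Gamma)\otimes\ell^2)$. The next lemma adapts the argument of Haagerup and Kraus for $\Cr(\Gamma)$.

\begin{lemma}\label{lem:AP}
Let $B$ be a unital \cst-algebra with a tracial state $\tau$, and let $g\mapsto w_g$ be a unitary representation of a countable group $\Gamma$ in $B$ with $\tau(w_g)=0$ for $g\ne e$. If $B$ has the OAP, then $\Gamma$ has the AP.
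\end{lemma}

\begin{proof}
For a bounded finite rank map $\Phi$ on $B$, put $\varphi(g)=\tau(w_g^*\Phi(w_g))$. The $w_g$ are orthonormal in $L^2(B,\tau)$, so Bessel's inequality shows that $\varphi\in\ell^2(\Gamma)\subseteq\mathrm{A}(\Gamma)$.

By Fell's absorption principle, $\Delta(\lambda_g)=w_g\otimes\lambda_g$ defines a $*$-homomorphism $\Cr(\Gamma)\to B\otimes\Cr(\Gamma)$. Let $\sigma$ be the GNS representation of $\tau$, and let $V\colon\ell^2(\Gamma)\to L^2(B,\tau)\otimes\ell^2(\Gamma)$ be the isometry $V\delta_h=w_h\otimes\delta_h$. Since $\tau(w_{gh}^*\Phi(w_g)w_h)=\varphi(g)$, we have
\[
m_\varphi(a)=V^*(\sigma\Phi\otimes\id)(\Delta(a))V\qquad(a\in\Cr(\Gamma)).
\]

Now fix $y$ and $\omega$ as in \eqref{eq:functional}. Write $\omega=\la(\,\cdot\otimes1)\xi,\eta\ra$ with $\xi,\eta\in\ell^2(\Gamma)\otimes\ell^2\otimes\ell^2$. There is a positive function $d\in c_0(\Gamma)$, acting on the first leg, such that $\xi=d\xi'$ and $\eta=d\eta'$ for some vectors $\xi',\eta'$. As $d$ is compact,
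\[
x=(1\otimes d\otimes1)\,(\Delta\otimes\id)(y)\,(1\otimes d\otimes1)\in B\otimes\KK(\ell^2(\Gamma)\otimes\ell^2).
\]
Using $Vd=(1\otimes d)V$ we find
\[
\omega\bigl((m_\varphi\otimes\id)(y)\bigr)=\bigl\la\bigl((\sigma\Phi\otimes\id)(x)\otimes1\bigr)(V\otimes1\otimes1)\xi',(V\otimes1\otimes1)\eta'\bigr\ra.
\]
The same formula holds for $\Phi=\id$ and $\varphi=1$. Hence, if $\Phi_i\to\id$ in the stable point-norm topology, then the associated functions $\varphi_i$ converge weak$^*$ to $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
The group $\Gamma=\SL(3,\ZZ)$ is generated by two elements \cite{Trott}, so there is a surjection $\FF\to\Gamma$. Its kernel is a nontrivial normal subgroup of $\FF$, and therefore contains non-commuting elements $a,b$. Discarding finitely many $n$, we may assume that the estimate in Proposition~\ref{prop:graphs}(\ref{it:gap}) holds for $a,b$ and all $n$. Put
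\[
Y_n=\SL(3,\ZZ/n\ZZ)\times X_n
\]
with the diagonal action of $\FF$. Then $Y_n$ covers $X_n$, so its girth tends to infinity.

Let $Q_n=1\otimes P_n$, which commutes with the action of $\FF$. The elements $a,b$ act trivially on the first factor. So $u_a+u_a^*+u_b+u_b^*$ equals $4$ on the range of $Q_n$ and has norm at most $7/2$ on its orthogonal complement. This gives a uniform spectral gap for $\FF$ on that complement. On the range of $Q_n$ we have the regular representation of $\SL(3,\ZZ/n\ZZ)$, which has a uniform spectral gap because $\Gamma$ has property (T). Hence the $Y_n$ are connected and $Y$ is an expander. Moreover $Q=\bigoplus_nQ_n$ is a continuous function of $u_a+u_a^*+u_b+u_b^*$, so $Q\in\Cu(Y)$.

Suppose that $\Cu(Y)$ has the OAP. Compressing the approximating maps shows that the corner $B=Q\,\Cu(Y)Q$ has the OAP as well. The unitaries $Qu_g\in B$ depend only on the image of $g$ in $\Gamma$, so they define a representation $w$ of $\Gamma$. For a free ultrafilter $\mathcal U$ on $\NN$ let
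\[
\tau(T)=\lim_{n\to\mathcal U}\frac{\Tr(T_n)}{\Tr(Q_n)}\qquad(T\in B).
\]
This state vanishes on compact operators, and every element of $B$ is block diagonal up to a compact operator, so $\tau$ is tracial. A nontrivial element of $\Gamma$ is nontrivial modulo $n$ for all large $n$, whence $\tau(w_g)=0$ for $g\ne e$. By Lemma~\ref{lem:AP}, the group $\SL(3,\ZZ)$ has the AP. This contradicts the theorem of Lafforgue and de la Salle \cite{LafforgueDeLaSalle}.
\end{proof}

\begin{remark}
The spaces $X$ and $Y$ are both expanders which look locally like the $4$-regular tree, and they are distinguished by the OAP of their uniform Roe algebras. Neither of them is a group. Our methods do not decide whether there is a non-exact countable group whose uniform Roe algebra has the OAP.
\end{remark}

\end{document}
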